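# Local existence for the motion of a compressible liquid whose free surface has corners, edges and cusps

Claude

*Autonomous unpublished manuscript*

**Abstract.** The motion of a compressible liquid body in vacuum is known to exist for a short time if the surface is regular and the inward pressure gradient has a positive lower bound. We relax both assumptions. In any dimension, and with vorticity, we prove local existence and uniqueness when the surface has acute corners, edges, vertices or cusps, at which the pressure gradient vanishes. At a conical point the rate of vanishing can range from linear to the rate of the Green function, both ends included. Acuteness is expressed by a bound for the torsion function. It is necessary when the pressure is nonnegative and the strain dominates the vorticity at the singular set.

## 1. Introduction

A perfect liquid surrounded by vacuum fills domains $\mathcal D_t\subset\mathbb R^n$, $n\ge2$, in which
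$$\rho D_tv+\nabla p=0,\qquad D_t\rho+\rho\operatorname{div}v=0,\qquad D_t=\partial_t+v\cdot\nabla .\tag{1.1}$$
The boundary is carried by the flow, and $p=0$ there. The equation of state $p(\rho)$ is smooth, with $p'>0$ and $p(\bar\rho)=0$ for some $\bar\rho>0$. Define the enthalpy by $h'(\rho)=p'(\rho)/\rho$, $h(\bar\rho)=0$, and put $e(h)=\log\rho$. Only values near the initial range of $h$ matter, so we take $e\in C^\infty(\mathbb R)$ with $e'>0$.

In terms of the flow map $x(t,y)$, $y\in\Omega=\mathcal D_0$, the problem is
$$\Phi_1:=x_{tt}+(\partial x)^{-T}\nabla h=0,\qquad \Phi_2:=\log\det\partial x+e(h)-e(h_0)=0,\qquad h|_{\partial\Omega}=0,\tag{1.2}$$
$$(x,x_t,h)|_{t=0}=(y,v_0,h_0).\tag{1.3}$$

Lindblad [L, Theorem 1.1] proved local existence for smooth compatible data on a domain diffeomorphic to a ball. He assumed the physical, or Taylor sign, condition
$$-\partial_\nu h_0\ge c_0>0\quad\text{on }\partial\Omega,\tag{1.4}$$
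where $\nu$ is the outer normal. Other proofs, extensions and estimates are in [T, CHS, LL, GLL]. Recently Luo and Zhang [LZ] proved Hadamard well-posedness for $n=3$, with velocity and surface in $H^s$ and enthalpy in $H^{s+1/2}$, $s>3$. Without surface tension, all these works require (1.4) and a surface better than $C^1$. The corners in [HLW] are contact points with a solid, and surface tension is present there.

At a corner of the free surface the gradient of a $C^1$ pressure vanishes, so (1.4) fails. This situation has been studied for incompressible irrotational flow in the plane. Kinsey and Wu [KW] and Wu [W] treated angled crests, which Agrawal [Ag] showed to be rigid. Córdoba, Enciso and Grubic [CEG1, CEG2] constructed crests of changing angle, where the Taylor coefficient vanishes linearly. These works reduce the problem to the boundary, using that the velocity is harmonic. We know of no earlier existence theorem for a compressible liquid with such a surface.

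Let $\Omega$ be bounded and open. Assume that any two points $y,z\in\Omega$ are joined in $\Omega$ by a curve of length $\lesssim|y-z|$. Let $r:\overline\Omega\to[0,1]$ be Lipschitz and positive in $\Omega$, and put
$$\Sigma=\{r=0\},\qquad\Gamma=\partial\Omega\setminus\Sigma,\qquad M=\Omega\cup\Gamma .$$
We assume that $\Omega$ is *smooth at scale $r$*. This means that, for $z\in\Gamma$, the set $(\Omega-z)/r(z)$ agrees in a fixed ball about $0$, after a rotation, with the region above a graph, and that these graphs are bounded in $C^\infty$. After replacing $r$ by a comparable function, we have $|\partial^\alpha r|\lesssim r^{1-|\alpha|}$.

Let $G$ be the inverse of $-\Delta$ on $H^1_0(\Omega)$, and let $\tau=G1$ be the torsion function. We call $\Omega$ *acute* if
$$\tau\lesssim r^2.\tag{1.5}$$
Smooth domains are acute, with $r=1$. So are domains with corners and edges of angle less than $\pi/2$, the regular tetrahedron, and domains with outward cusps; see section 2.

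For $w>0$ let $S(w)$ be the space of $u\in C^\infty(M)$ with $|\partial^\alpha u|\le C_\alpha wr^{-|\alpha|}$ for all $\alpha$. For time-dependent functions we require the same of every time derivative, uniformly in $t$. A *weight* is a positive function $w(y)$ with $w\in S(w)$.

Let $\nabla v_0\in S(1)$. A solution is *regular* if
$$x-y-tv_0\in S(r),\qquad h\in S(r^2).$$
The equations determine $x_j=\partial_t^jx|_{t=0}$ and $h_j=\partial_t^jh|_{t=0}$ from the data. The data are *compatible* if $h_j\in S(r^2)$ and $h_j|_\Gamma=0$ for all $j\ge0$. This is clearly necessary for a regular solution to exist.

**Theorem 1.1.** *Let $\Omega$ be acute, and let $\sigma$ be a weight with $r^K\lesssim\sigma\lesssim1$ for some $K$. Suppose that the data are compatible and that, for some $c_0>0$,*
$$\nabla v_0\in S(\sigma^{1/2}),\qquad-\partial_\nu h_0\ge c_0|\partial_\nu G\sigma|\quad\text{on }\Gamma.\tag{1.6}$$
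*Then for some $T>0$ the problem (1.2)–(1.3) has exactly one regular solution on $[0,T]$. The maps $x(t,\cdot)$ are bi-Lipschitz, and $-\partial_\nu h\ge\frac{c_0}2|\partial_\nu G\sigma|$ on $[0,T]\times\Gamma$.*

For $r=\sigma=1$ this is Lindblad's theorem. For $\sigma=1$ and general $r$, the sign condition reads $-\partial_\nu h_0\gtrsim r$.

To see what other weights give, let $\Omega$ have one conical point. Let $\lambda_1>2$ be the degree of the positive homogeneous harmonic function vanishing on the boundary of the cone. For a plane angle $\vartheta$ we have $\lambda_1=\pi/\vartheta$. If $\sigma=r^{\beta-2}$ with $\beta\ge2$, $\beta\neq\lambda_1$, then
$$|\partial_\nu G\sigma|\approx r^{\min(\beta,\lambda_1)-1}.$$
So the theorem covers every power rate that a positive superharmonic pressure of size $O(r^2)$ can have. The rate $r$ is that of [CEG2], and the rate $r^{\lambda_1-1}$ is that of [KW, W].

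The next theorem shows that there are data on every acute domain, and that (1.5) is the right geometric condition.

**Theorem 1.2.** *(a) Let $\Omega$ and $\sigma$ be as in Theorem 1.1. Suppose that $\operatorname{div}v_*=0$, $\nabla v_*\in S(\sigma^{1/2})$, $g\in C_c^\infty(\Omega)$, and*
$$h_*:=G\big(\operatorname{tr}(\nabla v_*)^2+g\big)\gtrsim G\sigma .$$
*For every $\delta>0$ there are data with $|\nabla v_0-\nabla v_*|\le\delta$ and $|h_0-h_*|\le\delta h_*$ that satisfy the hypotheses of Theorem 1.1 for a weight $\sigma_1$ with $G\sigma_1\approx G\sigma$.*

*(b) Let $\Omega$ be smooth at scale $r$. A regular solution with $h_0\ge0$, and with $\operatorname{tr}(\nabla v_0)^2\ge c>0$ near $\Sigma$, exists if and only if $\Omega$ is acute.*

In (a), for $\sigma=1$, one can take $g=0$ and $v_*=Ey$, where $E$ is any matrix with $\operatorname{tr}E=0<\operatorname{tr}E^2$. On a convex plane domain with one acute corner at $0$, the field $v_*=\nabla\operatorname{Re}(y_1+iy_2)^{1+\beta/2}$ realizes $\sigma=r^{\beta-2}$ for each $\beta\ge2$.

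We do not treat data of finite regularity, or Taylor coefficients vanishing to infinite order. Nor do we decide whether (1.5) is necessary without the strain condition in (b).

The main obstacle in the proof is sound. The nonlinear problem requires pointwise bounds with an exact rate of decay at $\Sigma$, while the acoustic energy is an unweighted $L^2$ quantity and waves can focus at $\Sigma$. We use weighted energies, and control the error caused by the weight through an elliptic estimate for the pressure. That estimate contains two extra time derivatives, but they come with a factor $r^2$. Interpolation in time trades them for a fixed number of derivatives of the unweighted energy, and a Nash–Moser iteration absorbs this loss.

A second obstacle is that the linear estimate gives slightly less decay than (1.6) requires. We recover the exact decay from the wave equation for $h$, at the price of a quadratic error in the inverse.

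Several tools are borrowed. The Lagrangian frame, the modified Lie derivatives, the recovery of space regularity from time derivatives, and the reduction to functions vanishing to all orders at $t=0$ come from [L]. The variable $q$ below is the good unknown of Alinhac [Al]. Strict supersolutions are used as in Ancona [An]. Scale-invariant norms for Euler flows appear in Elgindi and Jeong [EJ], and iteration with an approximate inverse goes back to Zehnder [Z].

Section 2 fixes notation and section 3 treats the Dirichlet problem. Sections 4 and 5 derive and solve the linearized equations. Sections 6 and 7 prove Theorem 1.1, and section 8 proves Theorem 1.2.

## 2. Patches, norms and examples of acute domains

Cover $M$ by patches $B_z$ with bounded overlap, on which $r\approx r(z)$. Each patch is the image of the unit ball, or of the half ball $\{y_n\ge0\}$ with its flat side mapped into $\Gamma$. After dilation by $1/r(z)$, the charts and their inverses have uniformly bounded derivatives of each order. We arrange that the images $B_z'$ of the (half) balls of radius $1/2$ still cover $M$. Local elliptic estimates then hold uniformly in the charts.

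For $u\in S(w)$ on $[0,T]$, $T\le 1$, put
$$\|u\|_s=\max_{j+|\alpha|\le s}\ \sup\ w^{-1}r^{|\alpha|}|\partial_t^j\partial_y^\alpha u| .$$
The weight is always that of the space to which $u$ is assigned. We call $u$ *flat* if $\partial_t^ju|_{t=0}=0$ for all $j\ge0$. A flat function extends by zero to $t<0$. The usual interpolation inequality, applied in the charts, therefore gives
$$\|u\|_j\lesssim\|u\|_i^{\frac{s-j}{s-i}}\|u\|_s^{\frac{j-i}{s-i}},\qquad i<j<s,\tag{2.1}$$
for flat $u$, with constants independent of $T$.

To check (1.5), note that $\tau$ is bounded and is the increasing limit of the torsion functions of smooth subdomains. Hence, for an open set $U$,
$$w\ge0\text{ and }-\Delta w\gtrsim1\text{ in }\Omega\cap U,\quad w\gtrsim1\text{ on }\Omega\cap\partial U\quad\Longrightarrow\quad\tau\lesssim w\text{ in }\Omega\cap U.\tag{2.2}$$

*Corners, edges and vertices.* Let $r\approx\operatorname{dist}(\cdot,\Sigma)$. Suppose that, uniformly near each $z\in\Sigma$, the domain lies between two $C^1$ faces that meet at $z$ at an angle $\vartheta\le\vartheta_0<\pi/2$. Let $\ell_1,\ell_2$ be the signed distances to their tangent planes, positive inward. Then $-\Delta(\ell_1\ell_2)=2\cos\vartheta$. So (2.2) applies in a small ball about $z$ with $w=\ell_1\ell_2+c|y-z|^2$, $c>0$ small, and gives (1.5). This includes every simplex with acute dihedral angles.

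*Cones.* If $\lambda_1>2$, the first Dirichlet eigenvalue of the cross section exceeds $2n$. Then $-\Delta(|y|^2H(y/|y|))=1$ has a solution $H\ge0$, and we take $w=|y|^2(H+\frac1{4n})$.

*Cusps.* For $\{|y'|<y_n^m\}$ with $m>1$, take $r\approx y_n^m$ and $w=2y_n^{2m}-|y'|^2$.

## 3. Weighted estimates for the Dirichlet problem

Until the proof of Theorem 1.2(b), $\Omega$ is acute. For bounded $f$, the function $Gf$ is then continuous on $\overline\Omega$ and vanishes on $\partial\Omega$. If $w\lesssim w'$ are bounded weights with $Gw\lesssim r^2w'$, Schauder estimates give
$$G:S(w)\to S(r^2w'),\qquad\|Gf\|_s\lesssim\|f\|_{s+1}.\tag{3.1}$$

**Lemma 3.1.** *The function $\theta=G\sigma/\tau$ is a weight, $\sigma\lesssim\theta\lesssim1$, and $|\partial_\nu G\sigma|\approx r\theta$ on $\Gamma$. Moreover*
$$G(\theta^\kappa)\lesssim r^2\theta^\kappa\quad(0\le\kappa<1),\qquad G(\theta^\kappa)\lesssim G\sigma\quad(\kappa>1).\tag{3.2}$$

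*Proof.* On $B_z$, write $G\sigma$ as the Green potential of $\sigma$ in $B_z$ plus a nonnegative harmonic function vanishing on $\Gamma\cap B_z$. Apply the interior and boundary Harnack inequalities, Hopf's lemma and Schauder estimates. They give a number $c_z\gtrsim\sigma(z)$ such that, in the chart on $B'_z$, the function $G\sigma/(c_zr(z)^2)$ is bounded in $C^\infty$ and comparable to $y_n$. In an interior patch it is comparable to $1$. The same holds for $\tau$, with $c_z\approx1$ by (1.5). Taking the quotient, and using $G\sigma\lesssim\tau$, proves the first assertions.

From $\Delta\tau=-1$ and $\Delta(\tau\theta)=-\sigma$ we compute
$$\Delta(\tau\theta^\kappa)=(\kappa-1)\theta^\kappa-\kappa\theta^{\kappa-1}\sigma+\kappa(\kappa-1)\tau\theta^{\kappa-2}|\nabla\theta|^2 .$$
For $0\le\kappa<1$ the maximum principle gives $(1-\kappa)G(\theta^\kappa)\le\tau\theta^\kappa$. For $\kappa>1$ it gives $(\kappa-1)G(\theta^\kappa)\le\kappa G(\theta^{\kappa-1}\sigma)\lesssim G\sigma$. ∎

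Since $\theta\gtrsim r^K$, we can fix $0<\varepsilon\le\frac12$ with $r\lesssim\theta^\varepsilon$. Put
$$\mu=\theta^{1-\varepsilon/2},\qquad\sigma_1=\sigma+\theta^{1+\varepsilon/2}.$$
By (3.2), $G\sigma_1\approx G\sigma$, so (1.6) also holds for $\sigma_1$, with another constant. *From now on we write $\sigma$ for $\sigma_1$*, leaving $\theta$ unchanged. Then
$$r\mu+\mu^2\lesssim\sigma\lesssim\theta\lesssim\mu,\qquad G\sigma\lesssim r^2\theta,\tag{3.3}$$
$$r^K\lesssim\mu\lesssim1,\qquad G\mu\lesssim r^2\mu.\tag{3.4}$$
The rest of this section and sections 4–5 use only (3.4). They therefore also apply with $\mu=1$.

Suppose that a vector field $Y$ has $Y/r$ and $\operatorname{div}Y$ in $L^1(\Omega)$, and has integrable flux on $\Gamma$. Then the divergence theorem holds with no contribution from $\Sigma$. To see this, insert a cutoff $\chi(r/\delta)$. Its gradient is $O(1/r)$ and is supported where $r\approx\delta$. All our integrations by parts are justified in this way, using the following Hardy inequality.

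**Lemma 3.2.** *For $q\in H^1(\Omega)$,*
$$\int q^2/r^2\lesssim\int|\nabla q|^2+\int_\Gamma q^2/r .$$

*Proof.* For large $C$, the function $\phi=r^2+C\tau\in S(r^2)$ satisfies $\phi\approx r^2$ and $-\Delta\phi\ge1$. The field $Y=q^2\nabla\phi/(\phi+\delta)$ has $Y/r\in L^1$. It satisfies $|Y|\lesssim q^2/r$ and
$$\operatorname{div}Y\le|\nabla q|^2-q^2/(\phi+\delta).$$
Integrate and let $\delta\to0$. ∎

**Lemma 3.3.** *For each patch $B_z$ there is a bounded, locally Lipschitz function $\omega>0$ on $M$ such that, uniformly in $z$,*
$$|\nabla\omega|\lesssim\frac\omega r,\qquad\int\omega r^2\mu^2\lesssim1,\qquad\omega r^2\mu^2\lesssim r^{-n}\text{ in }\Omega,\qquad\omega r^2\mu^2\gtrsim r^{-n}\text{ in }B_z.\tag{3.5}$$
*There is also $0<\varepsilon_0\le\frac14$ with the following property. Let $A$ be symmetric with $|A-I|+r|\nabla A|\le\varepsilon_0$. Suppose that $q\in H^1(\Omega)$, $\int_\Gamma q^2/r<\infty$, and $\operatorname{div}(A^{-1}\nabla q)=\operatorname{div}X+f$ with $X,f\in L^2$. Then, uniformly in $z$,*
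$$\int\omega\frac{q^2}{r^2}\lesssim\int_\Gamma\omega\frac{q^2}r+\int\omega\big(|X|^2+r^2f^2\big).\tag{3.6}$$

*Proof.* For large $C$, the function $\phi=r^2\mu+CG\mu\in S(r^2\mu)$ satisfies $\phi\approx r^2\mu$ and $-\Delta\phi\ge\mu$.

Let $d_r$ be the distance on $M$ in the metric $|dy|/r$, and put
$$k(y,z)=r(z)^{-n}e^{-\Lambda d_r(y,z)}.$$
Every weight satisfies $w(y)\le e^{Cd_r(y,z)}w(z)$. Applying this to $r$, we see that a $d_r$-ball of radius $R\ge1$ has measure at most $e^{C'R}$ with respect to $r^{-n}dy$. Hence, for large $\Lambda$,
$$\int\mu(y)k(y,z)\,dy\lesssim\mu(z),\qquad\int k(y,z)\phi(z)\,dz\lesssim\phi(y),\qquad k(\cdot,z)\le C_z\phi .$$

Consider the positive operator
$$\mathcal Kf=\int k(\cdot,y')\,G(f/r^2)(y')\,dy'.$$
By (3.4) it is bounded on $\phi L^\infty$. It is also bounded in the norm of $L^1(\mu\,dy)$, since $\int\mu\,G(f/r^2)=\int f\,G\mu/r^2$. As in Rubio de Francia's construction of weights, we sum a geometric series. For a small fixed $\delta>0$ put
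$$m=\sum_{j\ge0}(\delta\mathcal K)^j\frac{k(\cdot,z)}{\mu(z)},\qquad\psi=G(m/r^2),\qquad\omega=m/\phi .$$
Then $m\le C_z\phi$, $\int\mu m\lesssim1$, $|\nabla m|\lesssim m/r$, and $\mu m\gtrsim r^{-n}$ on $B_z$. Since $\mu m$ is comparable to a constant on each patch, the integral bound gives $\mu m\lesssim r^{-n}$. This proves (3.5).

The inequality $m\ge\delta\mathcal Km$ bounds the mean of $\psi$ over each patch by a multiple of $m$. Local estimates for $-\Delta\psi=m/r^2$, $\psi|_\Gamma=0$, then give
$$\psi+r|\nabla\psi|+r^2|\nabla^2\psi|\lesssim m .$$
Let $L=\operatorname{div}A^{-1}\nabla$. For small $\varepsilon_0$ it follows that $-L\phi\ge0$ and $-L\psi\ge m/(2r^2)$.

Put $u=q/\phi$. We have the identity
$$A^{-1}\nabla q\cdot\nabla(\psi u)=\phi\psi\,A^{-1}\nabla u\cdot\nabla u-\tfrac12u^2(\phi L\psi+\psi L\phi)+\tfrac12\operatorname{div}\big(u^2A^{-1}\nabla(\phi\psi)\big).$$
Test the equation for $q$ with $\psi u$. All terms are integrable, because $\omega$ is bounded and $q/r\in L^2$. We obtain
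$$\int\phi\psi|\nabla u|^2+\int\omega\frac{q^2}{r^2}\lesssim\int_\Gamma\omega\frac{q^2}r+\int\Big(\psi|X||\nabla u|+\omega|X|\frac{|q|}r+\omega|f||q|\Big).$$
Since $\psi/\phi\lesssim\omega$, the Cauchy–Schwarz inequality gives (3.6). ∎

## 4. The linearized equations

Let $(x,h)$ lie in the class of regular solutions, with $h|_\Gamma=0$ and $\partial x$ close to $I$. We do not assume that it solves the equations. Write $J=\det\partial x$, $v=x_t$ and $\nabla_x=(\partial x)^{-T}\nabla$. For a variation $(\xi,\eta)$ of $(x,h)$ put
$$W=J(\partial x)^{-1}\xi,\qquad\zeta=J^{-1}\nabla h,\qquad q=\eta-\zeta\cdot W=\eta-\xi\cdot\nabla_xh .$$
Differentiation and the Piola identity give
$$(\partial x)^T\Phi_1'(\xi,\eta)=(\partial x)^T\xi_{tt}+(\partial\nabla_xh)^T\xi+\nabla q,\qquad J\Phi_2'(\xi,\eta)=\operatorname{div}W+Je'(h)\eta .$$

We want to solve
$$\Phi_1'(\xi,\eta)=F,\qquad\Phi_2'(\xi,\eta)=H,\qquad\eta|_\Gamma=0,\tag{4.1}$$
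for flat $F\in S(r\mu)$ and $H\in S(\mu)$. The variation with $W=-\nabla G(JH)\in S(r\mu)$ and $\eta=0$ satisfies the last two equations. Subtracting it reduces us to $H=0$. With a new flat $F\in S(r\mu)$, the system becomes
$$\begin{aligned}(AW)_{tt}+(C_1W)_t+C_0W+\nabla q&=F,\\ \operatorname{div}W+b(q+\zeta\cdot W)&=0,\\ W\cdot\nu&=\gamma q\quad\text{on }\Gamma .\end{aligned}\tag{4.2}$$
Here
$$A=J^{-1}(\partial x)^T\partial x,\qquad b=Je'(h),\qquad\gamma=-J/\partial_\nu h,$$
so that $\zeta=-\nu/\gamma$ on $\Gamma$. The matrices $C_0,C_1\in S(1)$ are polynomials in $J^{-1}$, $\partial\nabla_xh$ and $\partial_t^j\partial x$, $j\le2$.

We also need the wave equation for the enthalpy. Since $\partial_t^2\log J=\operatorname{div}_xx_{tt}-\operatorname{tr}(\nabla_xv)^2$,
$$\Phi_3:=\partial_t^2\Phi_2-\operatorname{div}_x\Phi_1=-\Delta h+\mathcal N,\qquad\mathcal N=\partial_t^2e(h)-(\Delta_x-\Delta)h-\operatorname{tr}(\nabla_xv)^2.\tag{4.3}$$
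For a solution of (4.1), differentiating the definition of $\Phi_3$ gives
$$\Phi_3'(\xi,\eta)=H_{tt}-\operatorname{div}_xF+\operatorname{tr}(\nabla_x\Phi_1\nabla_x\xi).\tag{4.4}$$

## 5. Existence and estimates for the linearized system

Let $a\lesssim r$ be a weight and let $T\le1$. Assume that $\mathbf c=(A,C_0,C_1,b,\zeta/a)\in S(1)$, that $A$ is symmetric, and that $\zeta=-\nu/\gamma$ on $\Gamma$. Assume also that, for some $c>0$,
$$|A-I|+r|\nabla A|\le\varepsilon_0,\qquad T(\sup|C_0|+\sup|C_1|)\le\tfrac14,\qquad b\ge c,\qquad1/\gamma\ge ca.\tag{5.1}$$
In particular $\gamma\approx1/a\gtrsim1/r$.

**Theorem 5.1.** *For flat $F\in S(r\mu)$, the system (4.2) has exactly one flat solution $(W,q)\in S(r\mu)\times S(r^2\mu)$. There is an integer $d_0=d_0(n,K)$ such that, if $\lambda\ge1$ and*
$$\|\mathbf c\|_i\le L\lambda^{(i-2)_+},\qquad\|F\|_i\le L\lambda^i\qquad(0\le i\le s+d_0),\tag{5.2}$$
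*then $\|W\|_s+\|q\|_s\le C\lambda^{s+d_0}$. The constant $C$ may depend on $s$, $L$ and $c$, but not on $\lambda$ or $T$.*

*Proof.* We say that a flat solution has *finite energy* if it is smooth on $[0,T]\times M$ and if $W$, $q$ and $a^{-1/2}q|_\Gamma$ are smooth in $t$ with values in $L^2(\Omega)$, $H^1(\Omega)$ and $L^2(\Gamma)$. Lemma 3.2 then gives $\partial_t^jq/r\in L^2$ for all $j$. Solutions in $S(r)\times S(r^2)$ have finite energy, since $q=W\cdot\nu/\gamma$ on $\Gamma$ and $\int_\Gamma r\lesssim|\Omega|$.

*Step 1. The energy inequality.* Fix a patch $B_z$. In its chart let $X_i=\chi\partial_i$, where $\chi$ is a cutoff supported in $B_z$ and equal to $1$ on $B_z'$. We take $i<n$ in a boundary patch and $i\le n$ in an interior patch. These fields are bounded in $S(r)$, uniformly in $z$.

We regard $W$ as a vector density, $q$ as a scalar, and the first equation of (4.2) as an identity between one-forms. In this way the system keeps its form in every chart. The Lie derivative
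$$\mathcal L_XW=X\cdot\nabla W-W\cdot\nabla X+(\operatorname{div}X)W$$
satisfies $\operatorname{div}\mathcal L_XW=\operatorname{div}(X\operatorname{div}W)$. On $\Gamma$ it satisfies $\mathcal L_XW\cdot\nu=\operatorname{div}_\Gamma((W\cdot\nu)X)$. On one-forms, $\mathcal L_X\nabla q=\nabla Xq$.

Let $D^I$ denote a product of $|I|$ operators $\partial_t$ and $\mathcal L_{X_i}$. For $\ell\le s+d_0-2$ put
$$\mathbf W=\sum_{|I|\le\ell}\lambda^{-|I|}\big(|D^IW|+|\partial_tD^IW|\big),\qquad\mathbf q=\sum_{|I|\le\ell}\lambda^{-|I|}|D^Iq| .$$
For $|I|\le\ell$, Leibniz' rule and (5.2) give
$$\begin{aligned}A\partial_t^2D^IW+\nabla D^Iq&=R_I,\qquad|R_I|\lesssim\lambda^{|I|}(r\mu+\mathbf W),\\ \operatorname{div}\partial_tD^IW+b\,\partial_tD^Iq&=O\big(\lambda^{|I|}(\mathbf q+\mathbf W)\big),\\ \partial_tD^IW\cdot\nu-\gamma\,\partial_tD^Iq&=O(\lambda^{|I|}\gamma\mathbf q)\quad\text{on }\Gamma .\end{aligned}\tag{5.3}$$
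Indeed, consider a term $(D^{I_1}A)\partial_t^2D^{I_2}W$ with $|I_1|\ge1$. Its factors are $O(\lambda^{|I_1|-1})$ and $O(\lambda^{|I_2|+1}\mathbf W)$. The terms $(D^{I_1}b)\partial_tD^{I_2}q$ and $(D^{I_1}\gamma)\partial_tD^{I_2}q$ are handled in the same way. In all other terms a coefficient carries at most $|I_1|+2$ derivatives, which cost at most $\lambda^{|I_1|}$. Likewise
$$|\operatorname{div}D^IW|\lesssim\lambda^{|I|}(\mathbf q+r\mathbf W).\tag{5.4}$$

Let $\omega$ be either $1$ or the function of Lemma 3.3, and define
$$\mathcal E=\sum_{|I|\le\ell}\lambda^{-2|I|}\Big(\int\omega\big(A\partial_tD^IW\cdot\partial_tD^IW+|D^IW|^2+b|D^Iq|^2\big)+\int_\Gamma\omega\gamma|D^Iq|^2\Big).$$
Multiply the first line of (5.3) by $\omega\,\partial_tD^IW$, integrate the gradient term by parts, and use the other two lines. Since $\int\omega r^2\mu^2\lesssim1$, we get
$$\mathcal E'\lesssim1+\mathcal E+\int|\nabla\omega|\,\mathbf q\mathbf W,\qquad\mathcal E(0)=0.\tag{5.5}$$
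For $\omega=1$ this gives $\mathcal E\lesssim1$. By (5.4),
$$\|\operatorname{div}D^IW(t)\|_{L^2(\Omega)}\lesssim\lambda^{|I|},\qquad|I|\le s+d_0-2.\tag{5.6}$$
If $F=0$, the term $1$ in (5.5) is absent. This proves uniqueness.

*Step 2. A solution of finite energy exists.* Let $\mathcal V$ be the separable Hilbert space of fields $Z\in L^2$ with $\operatorname{div}Z\in L^2$ and $a^{1/2}Z\cdot\nu\in L^2(\Gamma)$. For $W\in\mathcal V$, define $q$ by the second equation of (4.2), and put $q_\Gamma=W\cdot\nu/\gamma$. The weak formulation is
$$\int\big((AW)_{tt}+(C_1W)_t+C_0W-F\big)\cdot Z-\int q\operatorname{div}Z+\int_\Gamma q_\Gamma\,Z\cdot\nu=0,\qquad Z\in\mathcal V .$$
Its Galerkin approximations with zero data are smooth and flat in $t$. Differentiate $j$ times and take $Z=\partial_t^{j+1}W$. This is the computation of Step 1 with $\omega=1$, with time derivatives only, and with $q_\Gamma$ in the boundary terms. It bounds every $\partial_t^jW$ in $\mathcal V$, uniformly in the approximation.

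A weak limit is a flat solution $W\in C^\infty([0,T];\mathcal V)$. Testing with $Z\in C_c^\infty(M)$ shows that (4.2) holds and that $q\in C^\infty([0,T];H^1)$ has trace $q_\Gamma$.

It remains to prove smoothness on $M$. With $\partial_t^{-1}=\int_0^t$, put
$$\mathcal PW=AW+\partial_t^{-1}(C_1W)+\partial_t^{-2}(C_0W).$$
For each $y$ this is an operator on $L^2(0,T;\mathbb R^n)$. It depends smoothly on $y$, and $\|\mathcal P-I\|\le\frac12$ by (5.1). So $\mathcal P$ and $\mathcal P^{-1}$ are coercive. The first equation of (4.2) reads
$$\mathcal PW=\partial_t^{-2}(F-\nabla q).\tag{5.7}$$

Suppose that all $\partial_t^jW$ lie in $H^l_{\rm loc}(M;L^2(0,T))$. By (4.2), all $\partial_t^jq$ then lie in $H^{l+1}_{\rm loc}$. We show by induction on $j$ that $\partial_t^jW\in H^{l+1}_{\rm loc}$.

By (5.7) and the induction hypothesis,
$$\partial_t^jW=\mathcal P^{-1}(Y-\nabla Q),\qquad Y\in H^{l+1}_{\rm loc},\qquad Q=\partial_t^{j-2}q .$$
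This field has divergence in $H^l_{\rm loc}$ and normal component $\partial_t^j(\gamma q)\in H^{l+1/2}_{\rm loc}(\Gamma)$. Thus $Q$ solves a Neumann problem for the coercive operator $\operatorname{div}\mathcal P^{-1}\nabla$. The difference quotient proof of elliptic regularity applies unchanged to Hilbert space valued functions, and gives $Q\in H^{l+2}_{\rm loc}$. This completes the induction on $j$. Induction on $l$ now gives smoothness.

*Step 3. The weighted bound.* Fix an integer $N\ge n+K+2$. Put $\ell=s+n+2$ and $d_0=n+N+4$, and let $\omega$ be the function of Lemma 3.3. With $g_I=\operatorname{div}D^IW$, the first line of (5.3) gives
$$\operatorname{div}(A^{-1}\nabla D^Iq)=\operatorname{div}(A^{-1}R_I)-\partial_t^2g_I .$$
Since $1/r\lesssim\gamma$, (3.6) implies
$$\int\omega\frac{\mathbf q^2}{r^2}\lesssim1+\mathcal E+\sum_{|I|\le\ell}\lambda^{-2|I|}\int\omega r^2|\partial_t^2g_I|^2.\tag{5.8}$$

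For fixed $y$, apply the $L^2$ interpolation inequality on $(-\infty,t]$, with time rescaled by $r(y)$. For every $\delta>0$ it gives
$$\int_0^tr^2|\partial_t^2g_I|^2\le\delta\int_0^tr^{-2}|g_I|^2+C_\delta\int_0^tr^{2N-2}|\partial_t^Ng_I|^2 .$$
We estimate the first term on the right by (5.4). For the second, (3.4) and (3.5) give
$$\omega r^{2N-2}\lesssim r^{2N-4-n-2K}\lesssim1,$$
so the unweighted bound (5.6) applies.

Integrate (5.8) in time and choose $\delta$ small. The left side is finite, so the term with $\delta$ can be absorbed:
$$\int_0^t\!\!\int\omega\frac{\mathbf q^2}{r^2}\lesssim\lambda^{2N}+\int_0^t\mathcal E .$$
The last term in (5.5) is $\lesssim\mathcal E+\int\omega\mathbf q^2/r^2$. Gronwall's lemma therefore gives, uniformly in $z$,
$$\sup_t\mathcal E+\int_0^T\!\!\int\omega\frac{\mathbf q^2}{r^2}\lesssim\lambda^{2N}.\tag{5.9}$$

*Step 4. Normal derivatives.* Divide $W$ and $F$ by $(r\mu)(z)$, divide $q$ by $(r^2\mu)(z)$, rescale $y$ by $r(z)$, and pass to the chart. The first two equations of (4.2) keep their form and the upper bounds for their coefficients.

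On $B_z'$ the operators $D^I$ are coordinate derivatives. Let $|\cdot|_2$ be the $L^2$ norm on $(0,T)\times B_z'$ in the chart, and let $\alpha$ be a space-time multi-index. We claim that
$$|\partial^\alpha W|_2\lesssim\lambda^{|\alpha|+N}\quad(|\alpha|\le\ell),\qquad|\partial^\alpha q|_2\lesssim\lambda^{|\alpha|+1+N}\quad(|\alpha|\le\ell-1).\tag{5.10}$$
By (5.9) and (3.5), this holds in an interior patch, and in a boundary patch when $\alpha_n=0$.

If $\alpha_n\ge1$, the first equation of (4.2) expresses $\partial^\alpha q$ through derivatives of $F$ and derivatives of $W$ of order at most $|\alpha|+1$, of which at most $\alpha_n-1$ are normal. For $W$ we use the second equation of (4.2) and the curl of (5.7):
$$\partial_nW^n=-\sum_{i<n}\partial_iW^i-b(q+\zeta\cdot W),$$
$$\partial_n(\mathcal PW)_i=\partial_i(\mathcal PW)_n+\partial_t^{-2}(\partial_nF_i-\partial_iF_n),\qquad i<n .$$
Apply $\partial^\alpha$ to both. The tangential block of $\mathcal P$ is coercive, so we obtain
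$$|\partial_n\partial^\alpha W|_2\lesssim\lambda^{|\alpha|+1}+\sum_{i<n}|\partial_i\partial^\alpha W|_2+\sum_{|\beta|\le|\alpha|}\lambda^{|\alpha|+1-|\beta|}|\partial^\beta W|_2+\sum_{\beta\le\alpha}\lambda^{|\alpha|-|\beta|}|\partial^\beta q|_2 .$$
Induction on the total order, and for each order on the number of normal derivatives, proves (5.10).

Finally, Sobolev's inequality with one time derivative and $n$ space derivatives gives $\|W\|_s+\|q\|_s\lesssim\lambda^{\ell+N}$. Its constant is independent of $T$ because the functions are flat. For each $s$, (5.2) holds with some $L$, so the solution lies in $S(r\mu)\times S(r^2\mu)$. ∎

## 6. The physical condition and an approximate inverse

We first show that compatible data satisfying (1.6) have more decay than was assumed.

**Lemma 6.1.** *We have $x_j\in S(r\mu)$ for $j\ge2$, and $\Delta h_j\in S(\sigma)$ for $j\ge0$.*

*Proof.* By $\Phi_1=0$, the coefficient $x_{j+2}$ is a linear combination of $\nabla h_0,\dots,\nabla h_j$ with coefficients in $S(1)$. By (4.3), $\Delta h_j=\partial_t^j\mathcal N|_{t=0}$. This expression consists of three kinds of terms:

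- terms from $e(h)$, each with an undifferentiated factor $h_i$;
- terms from $(\Delta_x-\Delta)h$, which involve only $h_i$ with $i<j$;
- products of at least two of $\partial x_1,\dots,\partial x_{j+1}$.

Suppose that all $h_j\in S(r^2\theta^\kappa)$, which is true for $\kappa=0$. Let $\kappa'=\min(\kappa+\varepsilon,1-\varepsilon/2)$, and assume inductively that $h_i\in S(r^2\theta^{\kappa'})$ for $i<j$. Then $\partial x_2,\dots,\partial x_{j+1}\in S(\theta^{\kappa'})$. Since $\partial x_1\in S(\sigma^{1/2})$, we get
$$\Delta h_j\in S(r^2\theta^\kappa+\theta^{\kappa'}+\sigma)\subset S(\theta^{\kappa'}).$$
Now $h_j=-G\Delta h_j$, so (3.1) and (3.2) give $h_j\in S(r^2\theta^{\kappa'})$.

After finitely many such improvements, $h_j\in S(r^2\mu)$ and $x_{j+2}\in S(r\mu)$ for all $j$. By (3.3),
$$\partial x-I\in S(\sigma^{1/2}),\quad h\in S(r^2\mu)\quad\Longrightarrow\quad\mathcal N\in S(r^2\mu+\sigma^{1/2}\mu+\sigma)\subset S(\sigma).\tag{6.1}$$
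The same implication holds for formal power series, which completes the proof. ∎

By Borel's lemma there are $x^0\in y+tv_0+S(r\mu)$ and $f^0\in S(\sigma)$ whose time derivatives at $t=0$ are $x_j$ and $-\Delta h_j$. Let $\mathcal F$ be the space of flat pairs $V=(u,f)\in S(r\mu)\times S(\sigma)$ on $[0,T]$. Put
$$x=x^0+u,\qquad h=G(f^0+f),\qquad P(V)=(\Phi_1,\Phi_3)(x,h).$$
By (3.1) and (3.3), $h\in S(r^2\theta)$. This is exactly the decay needed to preserve (1.6). By (6.1), $P(V)\in\mathcal F$.

**Theorem 6.2.** *There are $d$ and $T_0>0$ such that, for $T\le T_0$ and $\|V\|_d\le1$, there is a linear map $\Psi(V):\mathcal F\to\mathcal F$ with*
$$\|P(V)\|_s\lesssim1+\|V\|_{s+d},\qquad\|\Psi(V)g\|_s\lesssim\|g\|_{s+d}+\|V\|_{s+d}\|g\|_d,\tag{6.2}$$
$$\|P'(V)\Psi(V)g-g\|_0\lesssim\|P(V)\|_d\|g\|_d,\tag{6.3}$$
$$\|P'(V)Z\|_0\lesssim\|Z\|_d,\qquad\|P(V+Z)-P(V)-P'(V)Z\|_0\lesssim\|Z\|_d^2.\tag{6.4}$$
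*The last estimate assumes $\|V+Z\|_d\le1$. All constants are independent of $T$.*

*Proof.* Call bounds of the two forms in (6.2) *tame*. We let $d$ increase finitely many times during the proof. By (2.1) and (3.1), expressions built from derivatives, time integrals, products, smooth functions and $G$ obey tame bounds. With the weights recorded in (6.1), this gives the first estimate in (6.2). Taylor's formula gives (6.4).

Take $a=r\theta$ in section 5. In the same way, $\|\mathbf c\|_i\lesssim1+\|V\|_{i+d_1}$ for some $d_1$. At $t=0$ we have $A=I$ and $b\gtrsim1$, and $1/\gamma\gtrsim a$ by (1.6) and Lemma 3.1. Since $\|\mathbf c\|_2\lesssim1$, (5.1) holds if $T_0$ is small.

In (4.2), normalize $\|F\|_0=1$ and choose
$$\lambda^{s+d_0}=1+\|F\|_{s+d_0}+\|V\|_{s+d_0+d_1+2}.$$
Since $\|V\|_{d_1+2}\le1$, (2.1) gives (5.2). Theorem 5.1 then yields a tame bound for $(W,q)$. Hence (4.1) has a tame solution operator with values in $S(r\mu)\times S(r^2\mu)$.

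Given $g=(F,g_3)\in\mathcal F$, let $(\xi,\eta)$ solve (4.1) with
$$H=\partial_t^{-2}(g_3+\operatorname{div}_xF)\in S(\mu),$$
and put $\Psi(V)g=(\xi,-\Delta\eta)$. By (4.3) and (4.4),
$$-\Delta\eta=g_3+\operatorname{tr}(\nabla_x\Phi_1\nabla_x\xi)-\mathcal N'(\xi,\eta).$$
The second term lies in $S(\mu^2)$ and the third in $S(r^2\mu+\sigma^{1/2}\mu+\mu^2)$, with tame bounds. By (3.3), both spaces are contained in $S(\sigma)$. This proves the second estimate in (6.2).

Finally $\eta=G(-\Delta\eta)$, so
$$P'(V)\Psi(V)g-g=\big(0,\operatorname{tr}(\nabla_x\Phi_1\nabla_x\xi)\big).$$
This gives (6.3). ∎

## 7. Smoothing, iteration and uniqueness

There is a Schwartz function supported in $[0,\infty)$ with integral one and with all higher moments zero. It can be obtained by multiplicative convolution of Stein's kernel [S, Chapter VI, §3.2] with a bump function.

Given a flat $u\in S(w)$, split $u/w$ by a partition of unity subordinate to the patches. In each chart, convolve at scale $1/R$ with a tensor product of such kernels. Orient them so that only earlier times and larger values of $y_n$ are sampled. Then multiply by slightly larger cutoffs, sum, and multiply by $w$.

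The resulting operators $\Pi_R$, $R\ge1$, preserve flatness. Differentiating the kernel, and using Taylor's formula with the moment conditions, we get
$$\|\Pi_Ru\|_s\lesssim R^{s-i}\|u\|_i,\qquad\|(1-\Pi_R)u\|_i\lesssim R^{i-s}\|u\|_s,\qquad i\le s,\tag{7.1}$$
uniformly in $T$.

*Proof of Theorem 1.1.* Let $R_0\ge2$ and $R_{k+1}=R_k^{4/3}$. Put
$$V_0=0,\qquad Z_k=\Psi(V_k)P(V_k),\qquad V_{k+1}=V_k-\Pi_{R_k}Z_k .$$
We claim that, if $R_0$ is large and then $T$ is small,
$$\|V_k\|_{2d}\le1,\qquad\|P(V_k)\|_0\le R_k^{-1}\tag{7.2}$$
for all $k$. For $k=0$ this holds because $\|P(0)\|_0\lesssim T$.

Assume (7.2) up to $k$. The constants below do not depend on $k$, $R_0$ or $T$. By (6.2), $\|Z_k\|_s\lesssim1+\|V_k\|_{s+2d}$. So for $s\ge2d$,
$$1+\|V_{k+1}\|_s\le C_sR_k^{2d}(1+\|V_k\|_s).$$
Thus each step multiplies $R_k^{-9d}(1+\|V_k\|_s)$ by at most $C_sR_k^{-d}$. It follows that, for every $s$,
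$$\|V_k\|_s+\|P(V_k)\|_s+\|Z_k\|_s\le C_s'R_k^{9d}.$$

Interpolate this bound, at a very high index, with (7.2). This gives $\|P(V_k)\|_s\lesssim R_k^{-7/8}$ for every $s$. Since $\|Z_k\|_0\lesssim\|P(V_k)\|_d$, a second interpolation gives
$$\|Z_k\|_s\lesssim R_k^{-3/4}\quad\text{for every }s.\tag{7.3}$$
Hence $\|V_{k+1}\|_{2d}\le C\sum_iR_i^{-3/4}\le1$ for large $R_0$. By (6.3), (6.4) and (7.1),
$$\|P(V_{k+1})\|_0\lesssim\|P(V_k)\|_d^2+R_k^{-1}\|Z_k\|_{d+1}+\|Z_k\|_d^2\lesssim R_k^{-3/2}.$$
For large $R_0$ this is at most $R_{k+1}^{-1}$, which proves (7.2).

By (7.3), $V_k$ converges in every norm to some $V\in\mathcal F$ with $P(V)=0$. Then $\Phi_1=0$ and $\partial_t^2\Phi_2=0$. Since $\Phi_2$ is flat, it vanishes, and we have a regular solution.

We have $|\partial x-I|\lesssim t$ and $|\nabla h-\nabla h_0|\lesssim t\,r\theta$. For small $T$, the first bound and the assumption on curves in $\Omega$ make $x(t,\cdot)$ bi-Lipschitz. The second bound gives the stated sign condition.

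For uniqueness, decrease $T$ so that (5.1) also holds with the $\varepsilon_0$ belonging to $\mu=1$. Let $U\in S(r)\times S(r^2)$ be the difference between another regular solution and ours. It is flat, because the data determine all Taylor coefficients. Let $[0,t_1]$ be the largest interval on which $U=0$, and suppose $t_1<T$.

Every norm of $U$ on $[0,t]$ tends to zero as $t\downarrow t_1$. Moreover, $U$ solves (4.1) with right sides quadratic in $U$. The linear estimate with $\mu=1$, together with (2.1), gives on $[0,t]$, for some $d'$,
$$\|U\|_0\lesssim\|U\|_{d'}^2\lesssim\|U\|_0\|U\|_{2d'},$$
with constants independent of $t$. So $U=0$ slightly beyond $t_1$, a contradiction. ∎

## 8. Construction of compatible data and necessity of acuteness

*Proof of Theorem 1.2(a).* As before, $\sigma$ now denotes $\sigma_1$. We prescribe the compression, compute the enthalpy, and look for a fixed point at which the two agree near the boundary.

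Let $f=\sum_{j\ge1}f_jt^j/j!$ be a formal series with $f_j\in S(\sigma)$. We solve formally
$$\Phi_1=0,\qquad\log J=\tfrac12t^2g-f,\qquad h|_{\partial\Omega}=0,\qquad x_0=y,\quad x_1=v_*+\nabla Gf_1 .$$
The second equation holds to first order by the choice of $x_1$. Differentiating it twice, we see that it is equivalent to
$$-\operatorname{div}(A^{-1}\nabla h)=J\big(\operatorname{tr}(\nabla_xv)^2+g-f_{tt}\big).$$
This determines recursively $h_j=G(\operatorname{div}X_j+Y_j)\in S(r^2\mu)$ and $x_{j+2}\in S(r\mu)$. Here $X_j\in S(r\mu)$ is linear in $\nabla h_0,\dots,\nabla h_{j-1}$, with coefficients polynomial in $\partial x_1,\dots,\partial x_j$. The term $Y_j\in S(\sigma)$ is polynomial in $g$, $\partial x_1,\dots,\partial x_{j+1}$ and $f_2,\dots,f_{j+2}$.

Let $|u|_{w,k}$ be the supremum over the charts of the $C^{k,1/2}$ norm of $u/w$. Lemma 3.3 gives an $L^2$ bound on each patch, and Schauder estimates then give
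$$|G(\operatorname{div}X+Y)|_{r^2\mu,k+1}\lesssim|X|_{r\mu,k}+|Y|_{\mu,k'},\qquad k'=(k-1)_+ .$$
Put
$$\mathsf x(j,k)=\max_{1\le i\le j}|\partial x_i|_{\sqrt\sigma,k},\qquad\mathsf h(j,k)=\max_{0\le i\le j}|h_i|_{r^2\mu,k+1},\qquad\mathsf f(j,k)=\max_{1\le i\le j}|f_i|_{\sigma,k},$$
where empty maxima are zero. The recursion shows that
$$\begin{aligned}&\mathsf h(j,k)\text{ is bounded in terms of }\mathsf x(j,k),\ \mathsf x(j+1,k'),\ \mathsf f(j+2,k'),\\&\mathsf x(j,k)\text{ is bounded in terms of }\mathsf f(1,k),\ \mathsf h(j-2,k+1),\ \mathsf x(j-2,k+1).\end{aligned}\tag{8.1}$$

Let $\chi_j$ be a smooth cutoff that equals $1$ within distance $\epsilon_j$ of $\partial\Omega$, vanishes beyond distance $3\epsilon_j$, and has $|\nabla\chi_j|\lesssim1/\epsilon_j$. Define
$$\tilde f_j=\chi_j\,\partial_t^je(h)|_{t=0},\qquad j\ge1 .$$
The function $(r\mu)^{-1}\partial_t^je(h)|_{t=0}$ vanishes on $\partial\Omega$, and its gradient is bounded in terms of $\mathsf h(j,0)$. Its product with $\chi_j$ is therefore $O(\epsilon_j)$ with bounded gradient. Since $r\mu\lesssim\sigma$,
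$$|\tilde f_j|_{\sigma,0}\le\epsilon_j^{1/2}C\big(\mathsf h(j,0)\big),\qquad|\tilde f_j|_{\sigma,k}\le C\big(\epsilon_j,\mathsf h(j,k-1)\big)\quad(k\ge1).\tag{8.2}$$

We now choose $\epsilon_j$ and constants $M_{j,k}$ so that $f\mapsto\tilde f$ preserves the set
$$\mathcal C=\{f:\ \mathsf f(j,0)\le\delta,\ \mathsf f(j,k)\le M_{j,k}\text{ for all }j,k\ge1\}.$$
By (8.1), $\mathsf x(1,0)$ and $\mathsf h(0,0)$ are bounded. Let $m\ge1$. Suppose that $\epsilon_1,\dots,\epsilon_{m-1}$ have been chosen, and that we have bounds for $\mathsf f(j,k)$ and $\mathsf x(j,k)$ when $j+k\le m$, and for $\mathsf h(j,k)$ when $j+k\le m-1$. We proceed in the following order.

1. Use (8.1) to bound $\mathsf h(m-1,1)$, then $\mathsf x(m+1,0)$, then $\mathsf h(m,0)$.
2. Use (8.2) to choose $\epsilon_m$ so that $|\tilde f_m|_{\sigma,0}\le\delta$.
3. Take $k=1,\dots,m$ in turn. At that point $\mathsf h(m+1-k,k-1)$ is already bounded, so (8.2) gives a constant $M_{m+1-k,k}$ which $\tilde f$ respects. Imposing this bound on $f$ bounds $\mathsf h(m-1-k,k+1)$, by (8.1).
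4. Use (8.1) to bound the remaining $\mathsf x(j,k)$ with $j+k=m+1$.

This completes the induction on $m$.

The set $\mathcal C$ is nonempty, convex and compact in the product of countably many copies of $C^\infty(M)$. The map $f\mapsto\tilde f$ is continuous on it. Indeed, along a convergent sequence in $\mathcal C$ the coefficients $x_j,h_j$ stay bounded in their spaces, and any local limit solves the recursion, whose solution is unique. The Schauder–Tychonoff theorem gives a fixed point.

At the fixed point, $\Phi_1=0$ formally and every Taylor coefficient of $\Phi_2$ lies in $C_c^\infty(\Omega)$. Take $(v_0,h_0)=(x_1,h_0)$ as data. The recursion by which (1.2) determines the Taylor coefficients is local. By induction, these coefficients differ from our $x_j,h_j$ by elements of $C_c^\infty(\Omega)$. So the data are compatible.

Also $\nabla v_0\in S(\sigma^{1/2})$ and $|\nabla v_0-\nabla v_*|\lesssim\delta\mu$. By (3.3),
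$$|h_0-h_*|=\big|G\big(\operatorname{tr}(\nabla v_0)^2-\operatorname{tr}(\nabla v_*)^2-f_2\big)\big|\lesssim\delta\,G\sigma\lesssim\delta h_* .$$
For small $\delta$ we get $h_0\gtrsim G\sigma$. Both functions vanish on $\Gamma$, so (1.6) follows. ∎

*Proof of Theorem 1.2(b).* If $\Omega$ is acute, apply part (a) with $\sigma=1$, $g=0$ and $v_*=Ey$, where $\operatorname{tr}E=0<\operatorname{tr}E^2$. Theorem 1.1 then gives the required solution.

Conversely, suppose that such a regular solution exists. By (4.3),
$$-\Delta h_0=\operatorname{tr}(\nabla v_0)^2+O(r^2)\ge c/2\quad\text{where }r<\delta,$$
for some $\delta>0$. For small $c'>0$, the function $w=h_0+c'r^2$ satisfies the hypotheses of (2.2) on $\{r<\delta\}$. Hence $\tau\lesssim w\lesssim r^2$ there. Where $r\ge\delta$, (1.5) holds because $\tau$ is bounded. ∎
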